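\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bn}{\bar\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The Weyl Problem And Regularity In Riemannian Manifolds]
{The Weyl Problem And The Regularity Of Convex Hypersurfaces In Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study convex hypersurfaces of a Riemannian manifold, assuming no regularity except that the induced metric is $C^4$. If the intrinsic curvature is at least $c$ and the ambient curvature is at most $c$, we prove that the hypersurface is $C^{1,1}$ outside a totally geodesic lamination. For a smooth metric it is smooth at every point where some intrinsic curvature exceeds $c$. This extends Pogorelov's regularity theorem to variable ambient curvature and to the degenerate case, in all dimensions. We also solve the degenerate Weyl problem in every complete $3$-manifold with curvature bounded above.
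\end{abstract}

\maketitle

\section{Introduction}\label{Int}

The problem raised by H. Weyl in 1916 is to realize a metric of positive curvature on $S^2$ by a convex surface in $\mathbb R^3$. It has two classical solutions. L. Nirenberg \cite{Ni53} constructed a regular surface by the continuity method. A. D. Alexandrov \cite{Al48} constructed a possibly singular one, and A. V. Pogorelov proved the local theorem that \emph{every} convex surface whose metric is smooth and positively curved is smooth. Pogorelov later treated spaces of constant curvature \cite{Po58,Po73} and hypersurfaces \cite{Po75}.

When the curvature may vanish, the equation degenerates. After the work of J. A. Iaia \cite{Ia92}, a $C^{1,1}$ embedding in $\mathbb R^3$ was obtained by P. Guan and Y. Li \cite{GL94} and by J. Hong and C. Zuily \cite{HZ95}; see \cite{LW99} for estimates in higher dimensions. X. Jiang and Y. Shi \cite{JS26} have recently shown that this embedding need not be $C^2$. In $\mathbb H^3$, J.-E. Chang and L. Xiao \cite{CX15} embedded metrics with $K\ge-1$ when equality holds at finitely many points, and C.-Y. Lin and Y.-K. Wang \cite{LW15} removed that restriction.

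For an ambient space of variable curvature, Pogorelov \cite{Po61,Po73} solved the nondegenerate problem. F. Labourie \cite{La89} gave an approach by pseudoholomorphic curves, and showed that smooth elliptic solutions can degenerate only by folding along geodesics. Further existence theorems and estimates are due to C. Li and Z. Wang \cite{LW20} and S. Lu \cite{Lu20}. In the degenerate case, P. Guan and S. Lu \cite{GL17} bounded the curvature of a closed hypersurface in the presence of a suitable convex function.

These estimates apply to hypersurfaces already known to be regular. Pogorelov passed from such estimates to general convex surfaces by means of uniqueness theorems, which rely on constant ambient curvature. In this paper we estimate the singular hypersurface directly.

Throughout, $(N^{n+1},\bar g)$ is a smooth Riemannian manifold, $n\geq2$, and $(M^n,g)$ is a manifold with a $C^4$ metric. Neither is assumed complete. We call $X:M\to N$ a \emph{convex isometric immersion} if it preserves the lengths of curves and maps a neighborhood of each point homeomorphically onto an open part of the boundary of a convex body. A convex body is a compact geodesically convex set with nonempty interior, contained in a small strongly convex ball. The \emph{singular set} $S\subset M$ is the closed set of points near which $X$ is not $C^{1,1}$.

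Our main result is the following.

\begin{theorem}\label{Intt1}
Let $X:M\to N$ be a convex isometric immersion, and suppose that $\sec_N\le c\le\sec_M$ for some $c\in\mathbb R$. Then:\\
1) $S$ is a disjoint union of totally geodesic hypersurfaces of $M$, called leaves. A geodesic tangent to a leaf stays in that leaf as long as it is defined, and $X$ maps it to a geodesic of $N$.\\
2) At each point of $S$, all sectional curvatures of $M$ equal $c$.\\
3) If $g\in C^\infty$, then $X$ is $C^\infty$ near every point at which some sectional curvature of $M$ exceeds $c$.
\end{theorem}

The theorem is local. Thus in any $N$, a convex hypersurface with a smooth metric is smooth near each point $p$ with $\min\sec_M(p)>\max\sec_N(X(p))$. This is Pogorelov's regularity theorem for variable ambient curvature.

If $N$ has constant curvature, the hypothesis of Theorem \ref{Intt1} holds automatically, by Lemma \ref{gauss}. For example, a convex surface with a $C^4$ metric in a hyperbolic $3$-manifold, of any topological type, is $C^{1,1}$ unless $\{K=-1\}$ contains an entire geodesic. Singular leaves do occur, as cylinders over convex curves and boundaries of convex cores show. By \cite{JS26}, $C^{1,1}$ cannot be replaced by $C^2$.

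We derive Theorem \ref{Intt1} from a maximum principle for the singular set, which needs no curvature assumption. Let $\lambda_2$ denote the second largest eigenvalue and $\lambda_{\min}$ the smallest.

\begin{theorem}\label{Intt2}
Let $X:M\to N$ be a convex isometric immersion, $\alpha\in C^2(M)$ and $\beta\in C^2(N)$. If the restriction of $\alpha+\beta\circ X$ to $S$ has a local maximum at $p\in S$, then
\be\label{int1}
\lambda_2\big(\nabla^2\alpha(p)\big)+\lambda_{\min}\big(\bn^2\beta(X(p))\big)\le0 .
\ee
In particular, if $M$ is closed and $N$ carries a function with positive definite Hessian, then $X$ is $C^{1,1}$.
\end{theorem}

Finally we return to the Weyl problem and settle the borderline case of Pogorelov's existence theorem.

\begin{theorem}\label{Intt3}
Let $N^3$ be complete with $\sec_N\le c$, and let $g$ be a $C^4$ metric on $S^2$ with $K\ge c$, $K\not\equiv c$. Then:\\
1) Every convex isometric immersion $(S^2,g)\to N$ is $C^{1,1}$. If $g$ is smooth, it is smooth on $\{K>c\}$.\\
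2) Such an immersion exists, and its value and its (isometric) differential at one point can be prescribed. If $c\le0$ and $N$ is simply connected, it can be taken to be an embedding.
\end{theorem}

For $c\le0$, part 2) also follows by combining \cite{Po73} with \cite{GL17}. For $c>0$ the surface need not lie in a region carrying a convex function, and we construct a substitute. The condition $K\not\equiv c$ is needed in 1): the boundary of the intersection of two hemispheres of $S^3$ is isometric to the round $S^2$.

The main step is a maximum principle for the difference between the intrinsic and the extrinsic distance of two points. Doubling the variables is a familiar device for viscosity solutions \cite{IL90}, and G. Huisken \cite{Hu98} used it to compare arcs and chords of evolving curves. Here the two second variation formulas produce integrals of curvature, the Gauss equation produces curvature at the two endpoints, and these cancel up to the error of the trapezoid rule. This replaces differentiating the Gauss equation twice.

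The paper is arranged as follows. Section \ref{foh} collects facts about nonsmooth convex hypersurfaces. Section \ref{cae} contains the two-point estimate and the proof of Theorem \ref{Intt2}. Theorem \ref{Intt1} is proved in Section \ref{pot}, and Theorem \ref{Intt3} in Section \ref{apb}.

\section{Formulas on convex hypersurfaces}\label{foh}

Let $d(x,y)$ be the distance in $M$, let $d_N$ be the distance in $N$, and put $\rho(x,y)=d_N(X(x),X(y))$. We write $R(U,V)=R(U,V,U,V)$ for $|U\wedge V|^2$ times the sectional curvature. Barred quantities refer to $N$.

We work in a small strongly convex ball $B_0\subset M$ with $X(B_0)\subset\partial\Omega$, where $\Omega$ is a convex body, and use the following standard facts (see \cite{Ba78,Wa74}). Locally $\Omega$ is the epigraph of a semiconvex function. Its tangent cone $T_P\Omega$ at $P\in\partial\Omega$ is convex. An \emph{inner normal} is a unit vector $\nu$ with $\la\nu,T_P\Omega\ra\ge0$, and limits of inner normals are inner normals. We call a vector \emph{inward} if it lies in the interior of $T_P\Omega$. This is an open condition on the point and the vector. After shrinking $B_0$, there are $\mu\in(0,1)$ and a smooth unit vector field $E$ such that
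\be\label{foh1}
\mu d\le\rho\le d\ \text{ on }B_0\times B_0,\qquad \la E,\nu\ra\ge\mu\ \text{ for all inner normals along }X(B_0).
\ee

\subsection{Second derivatives}
The first lemma is a form of Liberman's lemma.

\begin{lemma}\label{lib}
If $f$ is smooth and $\bn f$ is inward at $X(p)$, then $f\circ X$ is semiconvex near $p$.
\end{lemma}

\begin{proof}
Within a small distance $s$ of $\Omega$, the nearest point projection onto $\Omega$ is $(1+Cs^2)$-Lipschitz. Indeed, move from two distinct foot points to the given points along geodesics in unit time. The distance $\ell$ of the moving points satisfies $\ell'(0)\ge0$ by convexity, and $\ell''\ge-Cs^2\ell$ by the second variation formula.

Let $\bar\gamma$ be the image under $X$ of a short unit speed geodesic, and let $\zeta\ge0$ be a test function. Move $\bar\gamma(t)$ by the flow of $-\bn f$ for time $s\zeta(t)$, $s>0$. The new curve avoids the interior of $\Omega$, and its projection to $\partial\Omega$ is no shorter than $\bar\gamma$. So the first variation of length is nonnegative, which says that
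\[(f\circ\bar\gamma)''\ge\bn^2f(\bar\gamma',\bar\gamma')\ge-C\]
in the sense of distributions. A Lipschitz function with this property is semiconvex in charts.
\end{proof}

Hence, in coordinates on $N$ whose gradients are inward, the components of $X$ are semiconvex. So at every $p$ there is a one-sided differential $X_*$, with
\[X(\exp_pv)=\exp_{X(p)}(X_*v+o(|v|)).\]
Its image is $\partial T_{X(p)}\Omega$. The velocity of the image of a geodesic has one-sided limits, and $X$ is $1$-Lipschitz. Therefore
\be\label{foh2}
|X_*v|=|v|,\qquad \la X_*v,X_*v'\ra\ge\la v,v'\ra .
\ee
By Alexandrov's theorem, at almost every point $X$ is twice differentiable, in the sense that $X$ has a second order expansion and $dX$, where it exists, has the corresponding first order expansion.

\begin{lemma}\label{gauss}
At such a point, $A=dX$ is a linear isometry onto its image and $\nabla dX=h\otimes\nu$, where $\nu$ is the inner normal and $h\ge0$. Moreover,
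\be\label{foh3}
R(U,V)-\bar R(AU,AV)=h(U,U)h(V,V)-h(U,V)^2 .
\ee
\end{lemma}

\begin{proof}
By \eqref{foh2}, $X^*\bar g=g$ wherever $dX$ exists. Choose coordinates in which both metrics are Euclidean to first order and $X(x)=(x+Y(x),u(x))$ with $Y,u=O(|x|^2)$. The linear terms of $X^*\bar g=g$ show that $\partial_i\partial_jY^k(0)$ is skew in $j,k$. It is also symmetric in $i,j$, so it vanishes. Thus $DY=o(|x|)$ and $Du=hx+o(|x|)$, and $h\ge0$ by convexity. The same equation now reads
\[\partial_iY^j+\partial_jY^i=P_{ij}(x)+o(|x|^2),\]
where $P_{ij}$ is the quadratic part of $g_{ij}(x)-\bar g_{ij}(x,0)-(hx)_i(hx)_j$. So $P$ is the $L^\infty_{\rm loc}$ limit of the symmetrized gradients of $s^{-3}Y(sx)$ as $s\to0$. Consequently
\[\partial_j\partial_kP_{il}+\partial_i\partial_lP_{jk}-\partial_i\partial_kP_{jl}-\partial_j\partial_lP_{ik}=0,\]
because symmetrized gradients satisfy this identity as distributions. This is \eqref{foh3}.
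\end{proof}

\subsection{Arcs and chords}

\begin{lemma}\label{chord}
$X$ is $C^{1,1}$ near $p$ if and only if $d-\rho\le Cd^3$ near $(p,p)$.
\end{lemma}

\begin{proof}
If $X\in C^{1,1}$, then geodesics are mapped to curves of bounded curvature, and the inequality follows. Conversely, let $d(x,y)=2s$ and let $o$ be the midpoint of $x,y$. Let $P,Q$ be the normal coordinates of $X(x),X(y)$ centered at $X(o)$. Then $|P|,|Q|\le s$ and $|P-Q|\ge2s-Cs^3$, so $|P+Q|\le Cs^2$. Thus the components of $X$ are both semiconvex and semiconcave.
\end{proof}

For $x\ne y$ in $B_0$, identify $T_xM$ and $T_yM$ by parallel transport along the segment from $x$ to $y$. Let $e$ be its unit tangent, and let $\perp$ denote the component orthogonal to $e$. Write $\nabla^2d\,[U,V]$ for the second derivative of $d(\exp_xsU,\exp_ysV)$ at $s=0$.

\begin{lemma}\label{svar}
$\nabla^2d\,[U,V]$ is a quadratic form in $(U^\perp,V^\perp)$. For $|U|,|V|\le2$,
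\[\nabla^2d\,[U,V]=\frac{|(V-U)^\perp|^2}{d}-\frac d2\big(R_x(U,e)+R_y(V,e)\big)+O\big(d^3+d|V-U|^2\big).\]
The same holds for $d_N$.
\end{lemma}

\begin{proof}
The left side is the index form $I(J)$ of the Jacobi field with end values $U^\perp,V^\perp$. Let $J_0$ interpolate these values linearly. Then $J-J_0=O(d^2)$ and $(J-J_0)'=O(d)$, so
\[I(J)=I(J_0)-I(J_0-J)=\frac{|(V-U)^\perp|^2}{d}-\int_0^dR(J_0,e)\,ds+O(d^3).\]
The curvature is $C^2$, so the integrand has second derivative $O(1+|V-U|^2/d^2)$. Apply the trapezoid rule.
\end{proof}

\section{A chord-arc estimate}\label{cae}

\subsection{The comparison function}
We want to bound $d-\rho$ by a multiple of $d^3/w^2$, where $w$ is a cutoff function. Since $X$ may have ridges, we have to modify this function. For $\delta>0$ and $d,w>0$, set
\[\varphi(d,w)=d\,\chi(t),\qquad \chi(t)=\frac\mu4\log(1+t^2),\qquad t=\frac{m(d)}{w},\qquad m(d)=\frac{(d+\delta)^{5/4}}{d^{1/4}}.\]
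Note that $m\ge d$ and that $m\to\infty$ as $d\to0$. Put $\chi_1=t\chi'$, $\chi_2=t\chi_1'$, $\sigma=d\,m'/m$ and $\sigma_1=d\,\sigma'$. Direct computation gives
\be\label{cae1}
0<\chi_1\le\min(2\chi,\mu/2),\qquad 0<\chi_2\le2\chi_1,\qquad -\tfrac14<\sigma<1,
\ee
\be\label{cae2}
\sigma_1=\tfrac15(1-\sigma)(1+4\sigma)\le\tfrac13(1-\sigma)(1+2\sigma).
\ee

\begin{lemma}\label{comp}
With $C$ independent of $\delta$, the function $\varphi$ satisfies:\\
1) $\chi/2\le\varphi_d\le\min(3\chi,\chi+\mu/2)$ and $\varphi_w=-d\chi_1/w$;\\
2) $d\,\varphi_{dd}\le2\varphi_d$, $|\varphi_{dw}|\le Ct^2/w$ and $|\varphi_{ww}|\le Cd\,t^2/w^2$;\\
3) the quadratic form $D^2\varphi$ is nonpositive on the vector $(3d,(1+2\sigma)w)$.
\end{lemma}

\begin{proof}
We have $\varphi_d=\chi+\sigma\chi_1$, so 1) and the bounds on $\varphi_{dw},\varphi_{ww}$ follow from \eqref{cae1}. Next,
\[d\,\varphi_{dd}=(\sigma+\sigma_1)\chi_1+\sigma^2\chi_2\le(\sigma+2\sigma^2+\sigma_1)\chi_1\le(1+2\sigma)\chi_1\le2\varphi_d .\]
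Along the straight line with velocity $(3d,(1+2\sigma)w)$ we have $(\log t)'=\sigma-1$ and $(\log t)''=9(\sigma_1-\sigma)+(1+2\sigma)^2$. Hence
\[\varphi''/d=6\chi_1(\sigma-1)+\chi_2(\sigma-1)^2+\chi_1(\log t)''\le\chi_1\big(9\sigma_1-3(1-\sigma)(1+2\sigma)\big),\]
which is nonpositive by \eqref{cae2}.
\end{proof}

\subsection{The two-point maximum principle}

\begin{lemma}\label{key}
Let $\eta=\alpha+\beta\circ X$. Suppose that $\eta(p)=0$ and that the left side of \eqref{int1} is positive. There are $r_0,\eps_0>0$ such that, for $0<\tau\le r\le r_0$, $0<\eps\le\eps_0$ and $\delta>0$, the function
\[\Phi(x,y)=d-\rho-\varphi(d,w),\qquad w=\eps\big(\eta(x)+\eta(y)+\tau\big),\]
has no local maximum with value $0$ in $\{x,y\in B_r(p):x\ne y,\ w>0\}$.
\end{lemma}

\begin{proof}
Suppose $(x,y)$ is such a maximum. All constants below are independent of $r,\tau,\eps,\delta$, and we take $r_0,\eps_0$ small as needed.

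Since $\chi(t)=1-\rho/d\le1-\mu$, we have $t\le C$. So $\chi$, $\chi_1$ and $\varphi_d$ are comparable to $t^2$. Define $\theta\in(0,\pi/2)$, $q$ and $\xi$ by
\[\cos\theta=1-\varphi_d\ge\mu/2,\qquad q=\eps/w,\qquad \xi=-\eps\varphi_w=qd\chi_1 .\]
Then $\sin\theta$ is comparable to $t$. From $|\eta|\le Cr$ and $d\le m=tw$ we get
\be\label{cae3}
q\ge\frac1{Cr}\ge1,\qquad d\le qd\le\eps t,\qquad \xi\le C\eps t^3 .
\ee
We will show that $q\le C$, which is a contradiction for small $r_0$.

Identify $T_xM$ with $T_yM$ as before. Identify $T_{X(x)}N$ with $T_{X(y)}N$ by parallel transport along the chord from $X(x)$ to $X(y)$, and let $\omega$ be the unit tangent of the chord. For vectors in $N$, $\perp$ refers to $\omega$.

\emph{Step 1. The conditions at the maximum.}
The one-sided derivative of $\Phi$ in a unit direction $v\in T_xM$ is nonpositive. Thus
\[\la\omega,X_*v\ra\le\cos\theta\,\la e,v\ra+C\xi\le1-t^2/C .\]
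The chord lies in $\Omega$, so $\omega\in T_{X(x)}\Omega$, and the inequality shows that $\omega$ has distance at least $t/C$ from the boundary of this cone. By \eqref{cae3}, $\omega+\xi\bn\beta$ is inward at $X(x)$. Likewise $-\omega+\xi\bn\beta$ is inward at $X(y)$.

Now $\Phi=\hat\Phi(x,y,X(x),X(y))$ with $\hat\Phi\in C^2$, and these two vectors are the gradients of $\hat\Phi$ in its last two variables. Choose coordinates near $X(x)$ and $X(y)$ with inward gradients, in which the corresponding partial derivatives of $\hat\Phi$ are positive. Lemma \ref{lib} then shows that $\Phi$ is semiconvex near $(x,y)$.

By Jensen's lemma \cite[Lemma A.3]{CIL92}, there are points $(x_k,y_k)\to(x,y)$ at which $\nabla\Phi\to0$ and $\nabla^2\Phi\le o(1)$, with $X$ twice differentiable at $x_k$ and $y_k$. The nonnegative forms $h$ at these points enter $\nabla^2\Phi$ with positive coefficients bounded away from zero, so they are bounded as $k\to\infty$. Passing to a subsequence, we obtain linear isometries $A_x,A_y$, inner normals $\nu_x,\nu_y$ orthogonal to their images, and forms $h_x,h_y\ge0$ satisfying \eqref{foh3}.

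For $U\in T_xM$ and $V\in T_yM$ write $\bar U=A_xU$, $\bar V=A_yV$, and
\[\ell_x(U)=\la\nabla\alpha,U\ra+\la\bn\beta,\bar U\ra,\qquad \cH_x(U)=\nabla^2\alpha(U,U)+\bn^2\beta(\bar U,\bar U).\]
Define $\ell_y,\cH_y$ in the same way, and put
\[a=\la\omega+\xi\bn\beta,\nu_x\ra>0,\qquad b=\la-\omega+\xi\bn\beta,\nu_y\ra>0,\]
\[d'=\la e,V-U\ra,\qquad w'=\eps\big(\ell_x(U)+\ell_y(V)\big).\]
In the limit, the first and second order conditions say that for all $U,V$
\be\label{cae4}
\la\omega,\bar U\ra=\cos\theta\,\la e,U\ra-\xi\ell_x(U),\qquad
\la\omega,\bar V\ra=\cos\theta\,\la e,V\ra+\xi\ell_y(V),
\ee
\be\label{cae5}
\begin{aligned}
a\,h_x(U,U)+b\,h_y(V,V)+\xi\big(\cH_x(U)&+\cH_y(V)\big)+\cos\theta\,\nabla^2d\,[U,V]\\
&\le\bn^2d_N[\bar U,\bar V]+D^2\varphi\,[d',w'],
\end{aligned}
\ee
where $D^2\varphi\,[d',w']=\varphi_{dd}d'^2+2\varphi_{dw}d'w'+\varphi_{ww}w'^2$.

\emph{Step 2. The two tangent planes.}
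Take a unit vector $U\perp e$ and $V=-U$. Then $d'=0$. Drop the terms with $h$ in \eqref{cae5} and use Lemmas \ref{svar} and \ref{comp}:
\[\frac{4\cos\theta}{d}\le\frac{|A_xU+A_yU|^2}{\rho}+C\big(d+\xi+d\,t^2q^2\big).\]
Since $\rho=d(1-\chi)$, \eqref{cae3} gives $|A_xU+A_yU|^2\ge4-Ct^2$, that is, $|A_xU-A_yU|\le Ct$. By \eqref{cae4}, both $A_xe$ and $A_ye$ equal $\omega+O(t)$. Therefore
\be\label{cae6}
A_x-A_y=O(t),\qquad \ell_x-\ell_y=O(t),\qquad \nu_x-\nu_y=O(t).
\ee
For the last relation, note that $\nu_y=\pm\nu_x+O(t)$. By \eqref{foh1} the minus sign forces $t\ge1/C$, and then there is nothing to prove.

Let $j=2\xi\cos\theta\,\ell_x(e)/\sin^2\theta=O(\eps t)$. Equation \eqref{cae4} gives the tangential parts of $\omega$ at both ends. Using $|\omega|=1$, \eqref{cae3} and \eqref{cae6}, we find
\be\label{cae7}
\begin{aligned}
&a^2\ \text{ and }\ |(A_xe)^\perp|^2\ \text{ equal }\ \sin^2\theta\,\big(1+j+O(t^2)\big),\\
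&b^2\ \text{ and }\ |(A_ye)^\perp|^2\ \text{ equal }\ \sin^2\theta\,\big(1-j+O(t^2)\big).
\end{aligned}
\ee
In particular $a-b=O(t^2)$. Also $\omega=A_xe+a\nu_x+O(t^2)$ and $\omega=A_ye-b\nu_y+O(t^2)$. Adding these,
\be\label{cae8}
A_xe+A_ye-2\omega=O(t^2).
\ee

\emph{Step 3. Use of the Gauss equation.}
Take $(U,V)=(e,0)$ in \eqref{cae5}. Here $\nabla^2d\,[e,0]=0$, $\xi\cH_x(e)=O(t^4/d)$, and
\[\bn^2d_N[A_xe,0]=|(A_xe)^\perp|^2\Big(\frac1\rho+O(d)\Big)=\frac{\sin^2\theta}{d}\big(1+j+O(t^2)\big).\]
Put $j_1=-2\eps d\,\varphi_{dw}\ell_x(e)/\sin^2\theta=O(\eps t)$. By Lemma \ref{comp} we have $d\,\varphi_{dd}\le2(1-\cos\theta)\le\sin^2\theta\,(1+Ct^2)$ and $\eps^2\varphi_{ww}=O(t^4/d)$. So
\[D^2\varphi\,[-1,\eps\ell_x(e)]\le\frac{\sin^2\theta}{d}\big(1+j_1+Ct^2\big).\]
For $(U,V)=(0,e)$ we have $d'=+1$, and by \eqref{cae6}, \eqref{cae7} the same bounds hold with $-j,-j_1$. Thus
\[a\,h_x(e,e)\le\frac{\sin^2\theta}{d}(2+j+j_1+Ct^2),\qquad b\,h_y(e,e)\le\frac{\sin^2\theta}{d}(2-j-j_1+Ct^2).\]

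Now let $|U|,|V|\le2$, and set
\[k_x=R_x(U,e)-\bar R_{X(x)}(\bar U,A_xe),\qquad k_y=R_y(V,e)-\bar R_{X(y)}(\bar V,A_ye).\]
These are bounded. By \eqref{foh3}, $0\le k_x\le h_x(U,U)h_x(e,e)$, and likewise at $y$. Multiply by $a^2$ and $b^2$, and use \eqref{cae7} and the bounds just obtained. With $j_2=(j-j_1)/2$ we get
\be\label{cae9}
a\,h_x(U,U)+b\,h_y(V,V)\ge\frac d2\big(k_x+k_y+j_2(k_x-k_y)\big)-Cd\,t^2 .
\ee

\emph{Step 4. Moving the chord parallel to itself.}
Let $\Pi\subset T_xM$ be a $2$-plane on which $\nabla^2\alpha\ge\lambda_2(\nabla^2\alpha(x))\,g$. The conditions
\[U\in\Pi,\qquad(\bar V-\bar U)^\perp=0,\qquad(1+2\sigma)\frac{d'}d=3\frac{w'}w\]
are $(n-2)+n+1$ homogeneous linear equations in $2n$ unknowns. Take a solution with $|U|^2+|V|^2=2$. By Lemma \ref{comp}, $D^2\varphi\,[d',w']\le0$. Also $|d'|\le Cqd\le C\eps t$. Writing $z=|(V-U)^\perp|$ and using \eqref{cae4}, we have
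\be\label{cae10}
|V-U|\le z+C\eps t,\qquad|\bar V-\bar U|=|\la\omega,\bar V-\bar U\ra|\le C\eps t .
\ee
Let
\[k=R_x(U,e)+R_y(V,e)-\bar R_{X(x)}(\bar U,\omega)-\bar R_{X(y)}(\bar V,\omega).\]
Since $\cos\theta$ and $\rho/d$ are $1+O(t^2)$, Lemma \ref{svar} gives
\be\label{cae11}
\bn^2d_N[\bar U,\bar V]-\cos\theta\,\nabla^2d\,[U,V]\le\frac d2\,k-\frac{\mu z^2}{2d}+Cd\,(t^2+z^2).
\ee
On the other hand, expand $k_x$ and $k_y$ in $A_xe-\omega$ and $A_ye-\omega$. By \eqref{cae10} and \eqref{cae8},
\[k_x+k_y=k-2\bar R_{X(x)}(\bar U,\omega,\bar U,A_xe+A_ye-2\omega)+O(t^2)=k+O(t^2).\]
Moreover $|j_2(k_x-k_y)|\le Ct(t+z)$. Insert \eqref{cae9} and \eqref{cae11} into \eqref{cae5}. The terms $dk/2$ cancel, and $Cd\,z^2$ can be absorbed because $d\le2r_0$. We are left with
\be\label{cae12}
\xi\big(\cH_x(U)+\cH_y(V)\big)+\frac{\mu z^2}{4d}\le Cd\,t^2 .
\ee
In particular $z^2\le Cr_0$, so $|V-U|$ is as small as we wish. By the choice of $\Pi$, the hypothesis and continuity, $\cH_x(U)+\cH_y(V)\ge1/C$. Since $\xi\ge qd\,t^2/C$, \eqref{cae12} gives $q\le C$.
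\end{proof}

\subsection{Proof of Theorem \ref{Intt2}}
Suppose \eqref{int1} fails. Subtract from $\alpha$ a constant and a small multiple of $d(p,\cdot)^2$. We may then assume that $\eta(p)=0$ and that $\eta<0$ on $S\cap\partial B$, where $B=B_r(p)$ and $r\le r_0$. Fix $\tau\in(0,r]$ with $\eta+\tau<0$ on $S\cap\partial B$. For $\delta>0$ let
\[\eps_\delta=\inf\frac{m(d)}{(\eta(x)+\eta(y)+\tau)\,\chi^{-1}(1-\rho/d)},\]
taken over $x,y\in\overline B$ with $\rho<d$ and $\eta(x)+\eta(y)+\tau>0$. We claim that $\eps_\delta$ has a positive lower bound independent of $\delta$.

Both factors in the denominator are bounded, and $m(d)\to\infty$ as $d\to0$. So $\eps_\delta$, if finite, is positive and attained at a pair $(x,y)$. With $\eps=\eps_\delta$, the function $\Phi$ is nonpositive and vanishes at $(x,y)$. If $\eps_\delta\le\eps_0$, Lemma \ref{key} shows that one of the two points, say $x$, lies on $\partial B$. As before $t\le C$, and so $d\le tw\le C\eps_\delta$.

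If $\eps_\delta$ is small enough, it follows that $x$ lies in the compact set $\partial B\cap\{\eta+\tau\ge0\}$, which does not meet $S$. Lemma \ref{chord} then gives $\chi(t)=1-\rho/d\le C'd^2$, with $C'$ independent of $\delta$. Hence $d/w\le t\le C''d$, and $1/C''\le w\le C\eps_\delta$. This proves the claim.

Near $(p,p)$ we have $\eta(x)+\eta(y)+\tau\ge\tau/2$. So the claim gives $d-\rho\le Cd\,m(d)^2$ there, uniformly in $\delta$. Letting $\delta\to0$, we get $d-\rho\le Cd^3$. By Lemma \ref{chord}, $p\notin S$, a contradiction. For the last assertion of the theorem, take $\alpha=0$ and maximize $\beta\circ X$ over $S$. \qed

\section{Proof of Theorem \ref{Intt1}}\label{pot}

In this section $\sec_N\le c\le\sec_M$. Fix $p\in S$ and $B=B_r(p)$. We take $r$ so small that the balls of radius at most $2r$ about $p$ and $X(p)$ are strongly convex, and $r<\pi/(8\sqrt c)$ if $c>0$. Such an $r$ can be chosen locally uniformly in $p$.

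\subsection{Flat pieces}
For surfaces in $\mathbb R^3$, the next lemma goes back to Alexandrov.

\begin{lemma}\label{seg}
Let $\gamma$ be a geodesic segment in $B$ whose endpoints satisfy $\rho=d$. Then every $2$-plane containing $\gamma'$ has curvature $c$.
\end{lemma}

\begin{proof}
Let $o,o'$ be the endpoints. The curve $X\circ\gamma$ is a geodesic. Let $x$ be an interior point, $v\perp\gamma'$ a unit vector at $x$, and $x_s=\exp_xsv$. Since $\rho\le d$, the first order terms of $\rho(o,x_s)$ and $\rho(o',x_s)$ show that the unit vector $X_*v$ is orthogonal to $X\circ\gamma$.

The function $d_N(X(o),\cdot)+d_N(X(o'),\cdot)$ has a critical point at $X(x)$. So the inequality $\rho(o,x_s)+\rho(o',x_s)\le d(o,x_s)+d(o',x_s)$ gives
\[\bn^2\big(d_N(X(o),\cdot)+d_N(X(o'),\cdot)\big)(X_*v,X_*v)\le\nabla^2\big(d(o,\cdot)+d(o',\cdot)\big)(v,v).\]
By Hessian comparison, each term on the left is at least its value in curvature $c$, and each term on the right is at most that value. Hence $\nabla^2d(o,\cdot)$ takes its model value along $\gamma$. The Riccati equation finishes the proof.
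\end{proof}

Let
\[\Lambda=\{v\in T_pM:\la X_*v,X_*v'\ra=\la v,v'\ra\ \text{for all }v'\in T_pM\}.\]
This is a linear subspace on which $X_*$ is linear. Indeed, let $v=a_1v_1+a_2v_2$ with $v_i\in\Lambda$, and $Y=a_1X_*v_1+a_2X_*v_2$. Then $|Y|=|v|$ and $\la Y,X_*v'\ra=\la v,v'\ra$ for all $v'$. Taking $v'=v$ gives $Y=X_*v$. Define
\[Q=\{\exp_pv:\ v\in\Lambda,\ |v|<r,\ \rho(p,\exp_pv)=|v|\}.\]
It is closed in $B$, and on it $X(\exp_pv)=\exp_{X(p)}X_*v$. Let $g_c$ be the metric of constant curvature $c$ on $B$ having the same normal coordinates at $p$ as $g$. Define $\bar g_c$ on $B_r(X(p))$ similarly.

\begin{lemma}\label{flat}
$Q$ is convex for $g_c$, and on $Q$ both $d$ and $\rho$ equal the distance of $g_c$. The metrics $g$ and $g_c$ agree to first order at each point of $Q$.
\end{lemma}

\begin{proof}
By Rauch's theorem, $g\le g_c$ and $\bar g_c\le\bar g$. So $X$ is $1$-Lipschitz from $g_c$ to $\bar g_c$. On $Q$ it agrees with the totally geodesic isometric embedding induced by $X_*|_\Lambda$. Hence the distances agree on $Q$, and $X$ must agree with that embedding along the $g_c$-segment between any two points of $Q$. This proves the first statement.

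By Lemma \ref{seg}, the Jacobi equation along the segment from $p$ to a point of $Q$ is that of the model space. So the nonnegative $C^1$ tensor $g_c-g$ vanishes on $Q$, and therefore so does its derivative.
\end{proof}

\begin{lemma}\label{face}
If $\alpha\in C^2$ and $\alpha|_{S\cap Q}$ has a local maximum at $x_0$, then $\lambda_2(\nabla^2\alpha(x_0))\le0$.
\end{lemma}

\begin{proof}
We may assume that $x_0$ is the only maximum point in $S\cap Q\cap D$, where $D\subset B$ is a closed ball about $x_0$. Let $F''+cF=1$, $F(0)=F'(0)=0$. For $o\in B$ put
\[\psi_o=F(\rho(o,\cdot))-F(d(o,\cdot))\le0 .\]
This has the form $\alpha_o+\beta_o\circ X$, with $\alpha_o=-F(d(o,\cdot))$ and $\beta_o=F(d_N(X(o),\cdot))$. Hessian comparison gives $\nabla^2\alpha_o\ge-(1+c\alpha_o)g$ and $\bn^2\beta_o\ge(1-c\beta_o)\bar g$. Thus
\be\label{pot1}
\lambda_{\min}(\nabla^2\alpha_o)+\lambda_{\min}(\bn^2\beta_o)\circ X\ge-c\,\psi_o .
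\ee

For small $s>0$, let $\Psi_s\le0$ be the mean of $s^{-1}\psi_{\exp_psv}$ over the unit vectors $v\in T_pM$. By the first variation formula,
\be\label{pot2}
\Psi_s=s^{-1}\psi_p-\Theta+o(1)\quad\text{uniformly on }D,
\ee
with $\Theta$ continuous. At a point $\exp_pv_0$ where $\psi_p=0$, $\Theta$ is a positive multiple of the mean of $\la X_*v_0,X_*v\ra-\la v_0,v\ra$. By \eqref{foh2}, $Q=\{\psi_p=0,\ \Theta\le0\}$, and $\Theta=0$ on $Q$.

In particular $\Psi_s(x_0)\to0$ as $s\to0$. Choose $L_s\to\infty$ with $L_s\Psi_s(x_0)\to0$, and let $x_s$ maximize $\alpha+L_s\Psi_s$ on $S\cap D$. Then $L_s\Psi_s(x_s)$ is bounded, so $\Psi_s(x_s)\to0$. By \eqref{pot2}, every limit point of $x_s$ lies in $Q$. It follows that $x_s\to x_0$ and $L_s\Psi_s(x_s)\to0$. Theorem \ref{Intt2} and \eqref{pot1} give
\[\lambda_2(\nabla^2\alpha(x_s))\le c\,L_s\Psi_s(x_s)\to0 .\qedhere\]
\end{proof}

\subsection{The leaves}
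Interior points of $Q$ are not singular, since $X=\exp\circ X_*\circ\exp_p^{-1}$ near them. So $p$ is a boundary point of $Q$. Choose coordinates $y=(y',y_n)$ on $B$, centered at $p$, in which the geodesics of $g_c$ are straight lines and $Q\subset\{y_n\le0\}$. We claim that
\be\label{pot3}
\Gamma_p:=\{y_n=0\}\subset S\cap Q .
\ee

We argue as in Hopf's lemma. Suppose \eqref{pot3} fails. Since $p\in S\cap Q$, some closed $(n-1)$-ball in $\Gamma_p$ meets $S\cap Q$ in exactly one point $x_0$, which lies on its boundary. Let $y'_0$ be the center of this ball. For small $\eps>0$, the function
\[\alpha=y_n+\eps|y'-y_0'|^{-2}\]
has a local maximum on $S\cap Q$ at a point $x$ near $x_0$. Let $v$ be the vector with $v'=y'(x)-y_0'$ and $d\alpha_x(v)=0$. The coordinate Hessian of $\alpha$ is positive on $v$. As $d\alpha(v)=0$ and straight lines are unparametrized geodesics of $g_c$, the Hessian for $g_c$ has the same value on $v$. By Lemma \ref{flat}, so does the Hessian for $g$. Hence, for large $L$, $\nabla^2e^{L\alpha}$ is positive definite on the plane spanned by $v$ and $\nabla\alpha\ne0$. This contradicts Lemma \ref{face} and proves \eqref{pot3}.

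By Lemma \ref{flat}, $\Gamma_p$ is a totally geodesic $(n-1)$-ball of radius $r$ on which $X$ preserves distances. Let $\Gamma'$ be any totally geodesic hypersurface through $p$ on which $X$ preserves distances. For $v\in T_p\Gamma'$ we have $X_*(-v)=-X_*v$, so $v\in\Lambda$ by \eqref{foh2}. Thus near $p$ we have $\Gamma'\subset Q\subset\{y_n\le0\}$, and so $\Gamma'$ coincides with $\Gamma_p$ near $p$.

The balls $\Gamma_p$, $p\in S$, therefore fit together into disjoint leaves. Since $r$ is locally uniform, a geodesic tangent to a leaf cannot leave it. This proves 1). Every $2$-plane in $T_pM$ contains a line tangent to $\Gamma_p$, so Lemma \ref{seg} gives 2).

\subsection{Higher regularity}
Let $g\in C^\infty$, and suppose some sectional curvature at a point $x$ exceeds $c$. By 2), near $x$ we can write $X=(Y,u\circ Y)$ in coordinates, where $u\in C^{1,1}$ and $Y$ is a $C^{1,1}$ diffeomorphism. Let $\sigma_2$ be the second elementary symmetric function. By \eqref{foh3}, in an orthonormal frame,
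\be\label{pot4}
\sigma_2(h)=f:=\sum_{i<j}\big(R_{ijij}-\bar R_{ijij}\big)\qquad\text{a.e.}
\ee
Here $f$ is Lipschitz and positive near $x$. Also $h=P^T(D^2u)P+P_0$, where the matrices $P,P_0$ are smooth functions of the point, $u$ and $Du$, and $P$ is invertible.

The matrix $h$ stays in a compact set $\{0\le h\le C,\ \sigma_2(h)\ge1/C\}$. On this set $\sqrt{\sigma_2}$ equals the infimum of its linearizations at the points of the set, and that infimum is a concave uniformly elliptic operator. Thus $u$ is a $W^{2,\infty}$ solution, hence a viscosity solution, of a concave uniformly elliptic equation with Lipschitz coefficients. By the theorems of Evans--Krylov and Caffarelli \cite[Theorems 6.6 and 8.1]{CC95}, $u\in C^{2,s}$ for some $s\in(0,1)$.

Suppose $u\in C^{k,s}$, $k\ge2$. The induced metric in graph coordinates has Christoffel symbols $\hat\Gamma\in C^{k-2,s}$. Since $Y$ is an isometry,
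\[\partial_i\partial_jY^l=\Gamma_{ij}^m\,\partial_mY^l-\hat\Gamma^l_{ab}(Y)\,\partial_iY^a\partial_jY^b\qquad\text{a.e.},\]
so $Y\in C^{k,s}$. Then $f,P,P_0\in C^{k-1,s}$, and Schauder theory for \eqref{pot4} gives $u\in C^{k+1,s}$. By induction $X$ is smooth. \qed

\section{The Weyl problem in a complete 3-manifold}\label{apb}

Let $M=(S^2,g)$ and $N$ be as in Theorem \ref{Intt3}. If $c\le0$, we replace $N$ by its universal cover. If $c>0$, we scale so that $c=1$. In that case $\diam M<\pi$, by Toponogov's maximal diameter theorem.

\subsection{A substitute for a convex function}
Let $c=1$. For $P\in N$, the map $\exp_P$ is a local diffeomorphism on the ball of radius $\pi$. By the Gauss lemma, a path from $P$ of length $l<\pi$ lifts to a path from $0$ in the closed ball of radius $l$. The next lemma follows the idea of Klingenberg's homotopy lemma.

\begin{lemma}\label{lift}
Let $c=1$ and let $X:M\to N$ be $1$-Lipschitz. For a path $\gamma$ from $o$ to $x$ of length less than $\pi$, the endpoint $\tilde X_o(x)\in T_{X(o)}N$ of the lift of $X\circ\gamma$ does not depend on $\gamma$. It is continuous in $(o,x)$, and $|\tilde X_o(x)|\le d(o,x)$.
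\end{lemma}

\begin{proof}
Fix $l<\pi$ and consider the compact space of $l$-Lipschitz loops $\gamma:\mathbb R/2\mathbb Z\to M$. Call $\gamma$ bad if the images of its two halves from $\gamma(0)$ to $\gamma(1)$ have lifts with different endpoints. Lifts depend continuously on $\gamma$, and $\exp$ is locally injective. So the set of bad loops is open and closed.

If this set is nonempty, take a bad loop with the least Lipschitz constant. It is not constant, and no nearby loop has a smaller Lipschitz constant. Hence it is a closed geodesic which locally minimizes length. But the second variation along its unit normal is $-\int K<0$. So there are no bad loops, and the lemma follows.
\end{proof}

\begin{lemma}\label{test}
Let $N_0\subset N$ be compact. There are $c_0,C>0$ with the following property. Let $X:M\to N_0$ be continuous, and $1$-Lipschitz if $c=1$. Then there is a continuous function $\eta$ on $M$, with $|\eta|\le C$, which at every $x\in M$ is touched from below by a function $\alpha+\beta\circ X$. Here $\alpha$ and $\beta$ are $C^2$ near $x$ and $X(x)$, their $2$-jets at these points are bounded by $C$, and
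\be\label{apb1}
\lambda_{\min}\big(\nabla^2\alpha(x)\big)+\lambda_{\min}\big(\bn^2\beta(X(x))\big)\ge c_0 .
\ee
\end{lemma}

\begin{proof}
If $c\le0$, take $\alpha=0$, $\beta=d_N(P,\cdot)^2$ and $\eta=\beta\circ X$. If $c=1$, put
\[I(x)=\int_M\cos d(o,x)\,do,\qquad \eta(x)=I(x)-\int_M\cos|\tilde X_o(x)|\,do .\]

Along a unit speed geodesic, $f=\cos d(o,\cdot)$ satisfies $f''+f\ge0$ as a measure, because $K\ge1$. Given a unit vector $v\in T_xM$, choose $o$ with $K(o)>1$, lying neither on the cut locus of $x$ nor on the geodesic tangent to $v$. Then $f$ is $C^2$ near $x$, and Sturm comparison gives $\nabla^2f(v,v)+f>0$. This persists for nearby $(o,x,v)$. By compactness, $I''+I\ge2c_0>0$ along all unit speed geodesics. So $I$ is semiconvex, and for a subgradient $v_0$ at $x$ it is touched from below by
\[\alpha(\exp_xv)=I(x)+\la v_0,v\ra+\tfrac12\big(c_0-I(x)\big)|v|^2 .\]

Let $G_o$ be the local inverse of $\exp_{X(o)}$ with $G_o(X(x))=\tilde X_o(x)$, and let $\beta=-\int_M\cos|G_o|\,do$. Then $\eta=I+\beta\circ X$ near $x$. The $2$-jet of $\beta$ is bounded because $|\tilde X_o|\le\diam M<\pi$. Since $\sec_N\le1$, Hessian comparison for the pulled back metrics gives
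\[\bn^2\beta(X(x))\ge\Big(\int_M\cos|\tilde X_o(x)|\,do\Big)\bar g\ge I(x)\,\bar g .\]
This proves \eqref{apb1}.
\end{proof}

\subsection{Proof of Theorem \ref{Intt3}}
Let $X$ be a convex isometric immersion, and take $\eta$ from Lemma \ref{test}. If $S\ne\emptyset$, then at a maximum point of $\eta|_S$ the inequality \eqref{apb1} contradicts Theorem \ref{Intt2}. Together with Theorem \ref{Intt1}, this proves 1).

For 2) we use the following theorem.

\begin{theorem}[Pogorelov \cite{Po61}, {\cite[Chapter VI]{Po73}}]\label{pog}
Let $N^3$ be smooth and complete with $\sec_N<c'$, and let $g'$ be a smooth metric on $S^2$ with $K>c'$. Then there is a smooth isometric immersion $(S^2,g')\to N$ with any prescribed value and isometric differential at one point.
\end{theorem}

Choose smooth metrics $g_k\to g$ in $C^4$ with $K_k>c$, and with $g_k\le g$ if $c=1$. For $c\ne0$ they are obtained by scaling and smoothing. For $c=0$ we smooth $e^{2u/k}g$, where $u$ is a smooth function with $\Delta u<0$ on $\{K=0\}$.

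Theorem \ref{pog} gives immersions $X_k$ of $g_k$ whose $1$-jets at the given point converge to the prescribed one. Their images lie in a fixed compact set. By the Gauss equation, the principal curvatures satisfy $\kappa_1\ge\kappa_2>0$ and $\kappa_1\kappa_2\le C$. Given Lemma \ref{test}, the bound for $\kappa_1$ follows the argument of Guan and Lu \cite{GL17}. It is short in two dimensions, so we give it, omitting the index $k$.

Let $L$ be large, and let $\kappa_1e^{L\eta}$ attain its maximum at $x$, with $\kappa_1(x)\ge1$. Let $\zeta=\alpha+\beta\circ X$ touch $\eta$ from below at $x$. Extend a principal frame at $x$ by radial parallel transport. Then $\log h_{11}+L\zeta$ has a local maximum at $x$, so at this point
\be\label{apb2}
h_{11,i}=-L\kappa_1\zeta_i,\qquad h_{11,ii}\le\kappa_1\big(L^2\zeta_i^2-L\zeta_{ii}\big).
\ee
For large $k$, \eqref{apb1} gives $\zeta_{ii}\ge c_0/2-C\kappa_i$. Below, $C$ and the $O$-terms are independent of $k$ and $L$, while $C_L$ may depend on $L$. The Codazzi and Ricci identities give
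\be\label{apb3}
h_{12,1}=h_{11,2}+O(1),\qquad h_{22,11}=h_{11,22}+O(\kappa_1).
\ee
In the Gauss equation $\det h=f$, the function $f$ is $K$ minus a quadratic form in the normal. Hence $|f_1|\le C\kappa_1$, and by \eqref{apb2} and \eqref{apb3}, $|f_{11}|\le C\kappa_1^2+C_L\kappa_1$. Differentiating the Gauss equation,
\[\kappa_1h_{22,1}+\kappa_2h_{11,1}=f_1,\qquad
\kappa_1h_{22,11}+\kappa_2h_{11,11}+2h_{11,1}h_{22,1}-2h_{12,1}^2=f_{11}.\]
The first identity gives $|h_{22,1}|\le C_L$. By \eqref{apb2}, $\kappa_2h_{11,11}\le C_L\kappa_1$. The second identity, \eqref{apb2} and \eqref{apb3} now give
\[2L^2\kappa_1^2\zeta_2^2-C\kappa_1^2-C_L\kappa_1\le\kappa_1h_{11,22}\le L^2\kappa_1^2\zeta_2^2-\tfrac12Lc_0\kappa_1^2+C_L\kappa_1 .\]
Fixing $L$ with $Lc_0/2\ge C+1$ bounds $\kappa_1(x)$. Since $|\eta|\le C$, $\kappa_1$ is bounded everywhere, uniformly in $k$.

A subsequence of $X_k$ therefore converges in $C^1$ to a $C^{1,1}$ isometric immersion $X$ of $g$ with the prescribed $1$-jet. Near each point, $X_k$ is a graph dividing a strongly convex ball of fixed radius. The inner part is connected and locally convex, hence convex. These parts converge to a convex body, so $X$ is a convex isometric immersion.

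Finally, let $c\le0$ and let $N$ be simply connected. By S. Alexander's theorem \cite{Al77}, each $X_k$ is an embedding onto the boundary of a compact convex set. So $X$ maps into the boundary of a compact convex set $\Omega$. By invariance of domain, $\Omega$ cannot have dimension at most $2$, and $X:S^2\to\partial\Omega$ is a local homeomorphism between spheres. Thus $X$ is an embedding. \qed

\begin{thebibliography}{99}

\bibitem{Al77} S. Alexander, \emph{Locally convex hypersurfaces of negatively curved spaces}, Proc. Amer. Math. Soc. 64 (1977), 321--325.

\bibitem{Al48} A. D. Alexandrov, \emph{Intrinsic geometry of convex surfaces} (Russian), OGIZ, Moscow--Leningrad, 1948.

\bibitem{Ba78} V. Bangert, \emph{Konvexe Mengen in Riemannschen Mannigfaltigkeiten}, Math. Z. 162 (1978), 263--286.

\bibitem{CC95} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

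\bibitem{CX15} J.-E. Chang and L. Xiao, \emph{The Weyl problem with nonnegative Gauss curvature in hyperbolic space}, Canad. J. Math. 67 (2015); arXiv:1209.4665.

\bibitem{CIL92} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem{GL94} P. Guan and Y. Li, \emph{The Weyl problem with nonnegative Gauss curvature}, J. Differential Geom. 39 (1994), 331--342.

\bibitem{GL17} P. Guan and S. Lu, \emph{Curvature estimates for immersed hypersurfaces in Riemannian manifolds}, Invent. Math. 208 (2017), 191--215.

\bibitem{HZ95} J. Hong and C. Zuily, \emph{Isometric embedding of the 2-sphere with nonnegative curvature in $\mathbb R^3$}, Math. Z. 219 (1995), 323--334.

\bibitem{Hu98} G. Huisken, \emph{A distance comparison principle for evolving curves}, Asian J. Math. 2 (1998), 127--133.

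\bibitem{Ia92} J. A. Iaia, \emph{Isometric embeddings of surfaces with nonnegative curvature in $\mathbb R^3$}, Duke Math. J. 67 (1992), 423--459.

\bibitem{IL90} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem{JS26} X. Jiang and Y. Shi, \emph{Sharp regularity in the degenerate Weyl problem}, arXiv:2612.34009.

\bibitem{La89} F. Labourie, \emph{Immersions isom\'etriques elliptiques et courbes pseudo-holomorphes}, J. Differential Geom. 30 (1989), 395--424.

\bibitem{LW20} C. Li and Z. Wang, \emph{The Weyl problem in warped product spaces}, J. Differential Geom. 114 (2020); arXiv:1603.01350.

\bibitem{LW99} Y. Li and G. Weinstein, \emph{A priori bounds for co-dimension one isometric embeddings}, Amer. J. Math. 121 (1999), 945--965.

\bibitem{LW15} C.-Y. Lin and Y.-K. Wang, \emph{On isometric embeddings into anti-de Sitter space-times}, Int. Math. Res. Not. (2015); arXiv:1401.6026.

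\bibitem{Lu20} S. Lu, \emph{On Weyl's embedding problem in Riemannian manifolds}, Int. Math. Res. Not. (2020); arXiv:1608.07539.

\bibitem{Ni53} L. Nirenberg, \emph{The Weyl and Minkowski problems in differential geometry in the large}, Comm. Pure Appl. Math. 6 (1953), 337--394.

\bibitem{Po58} A. V. Pogorelov, \emph{On the regularity of convex surfaces with a regular metric in spaces of constant curvature}, Dokl. Akad. Nauk SSSR 122 (1958), 186--187.

\bibitem{Po61} A. V. Pogorelov, \emph{Isometric immersion in the large of a two-dimensional Riemannian manifold into a three-dimensional one}, Dokl. Akad. Nauk SSSR 137 (1961), 282--283.

\bibitem{Po73} A. V. Pogorelov, \emph{Extrinsic geometry of convex surfaces}, Transl. Math. Monogr. 35, Amer. Math. Soc., 1973.

\bibitem{Po75} A. V. Pogorelov, \emph{Regularity of convex hypersurfaces with a regular metric}, Dokl. Akad. Nauk SSSR 224 (1975), 39--42.

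\bibitem{Wa74} R. Walter, \emph{On the metric projection onto convex sets in Riemannian spaces}, Arch. Math. 25 (1974), 91--98.

\end{thebibliography}

\end{document}
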